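\documentclass[reqno]{amsart}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IK}{\mathbb{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\gen}{\mathsf{gen}}
\newcommand{\reg}{\mathsf{reg}}
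\newcommand{\git}{/\mkern-5mu/}
\newcommand{\too}{\longrightarrow}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mtheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[A Delzant theorem for reductive group actions]{A Delzant theorem for reductive group actions in algebraic\\ and holomorphic symplectic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

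\begin{abstract}
Theorems of Delzant and Knop classify compact multiplicity-free Hamiltonian manifolds by their moment polytopes and generic stabilizers. We prove the corresponding classification for every connected complex reductive group $G$. Our objects are the normal affine multiplicity-free Hamiltonian $G$-varieties $M$ for which $M\git G$ is finite over $\fg\git G$. They may be singular, and they include hypertoric and hyperspherical varieties. The principal decomposition class of $M$ leads to an affine space with an action of a finite group, and an arrangement of rational hyperplanes in this space replaces the polytope. We give a complete set of invariants and determine which invariants occur. The only one that is not combinatorial is a closed polynomial $2$-form, and it becomes invisible in the holomorphic category. In particular, a smooth and simply connected $M$ is determined as a holomorphic Hamiltonian $G$-space by the Lie-theoretic data of its principal slice and the hyperplanes over which $M\too M\git G$ has reducible fibers.
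\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Context}
A Hamiltonian action is called \textit{multiplicity-free} if its general orbits are coisotropic. For compact groups, the classification of such actions is one of the main achievements of the symplectic slice theorems. Delzant treated tori and groups of rank two \cite{Del88,Del90}, and conjectured the general answer. After work of Woodward \cite{Woo} and Losev \cite{Los-Knop}, the conjecture was proved by Knop \cite{Kno11}.

Crooks, Goldin, and Loizides \cite{CGL} have carried the slice theorems over to complex reductive groups. In their theory, a \textit{principal decomposition class} takes the place of the principal face of the Weyl chamber. They also show that the chamber itself has no complex counterpart, so there is no evident place for a moment polytope to live. One is led to ask what the complex slice theory classifies, and by which invariants.

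There are many spaces to classify. Affine multiplicity-free Hamiltonian varieties include hypertoric varieties \cite{BD}, cotangent bundles of smooth affine spherical varieties \cite{Kno90}, the product of $G$ with a principal Slodowy slice, the affine closure of $T^*(G/U)$ \cite{GK}, and the isolated symplectic singularities found in \cite{BBFJLS}. They also include the \textit{hyperspherical varieties} on which the relative Langlands duality of Ben-Zvi--Sakellaridis--Venkatesh is built \cite{BZSV}.

The classification results known to us concern tori or linear data. Losev classified multiplicity-free Hamiltonian actions of complex tori on Stein manifolds \cite{Los-tori}. Arbo and Proudfoot conjectured that hypertoric varieties are characterized by their torus actions \cite{AP}, and Namikawa proved such a characterization among conical symplectic varieties \cite{Nam}. Knop and Losev listed the multiplicity-free symplectic representations \cite{Kno06,Los-rep}. The structure theorem of \cite{BZSV} presents a hyperspherical variety as a Whittaker induction of a symplectic representation; it does not recover the variety from invariants of its moment map.

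\subsection{Objectives}
We pursue the following objectives for an arbitrary connected complex reductive group.
\begin{itemize}
\item[(i)] Identify the object that replaces the moment polytope.
\item[(ii)] Classify affine multiplicity-free Hamiltonian varieties, allowing singularities and arbitrary generic stabilizers. This should include both a uniqueness theorem and an existence theorem.
\item[(iii)] Compare algebraic and holomorphic isomorphism for these varieties.
\end{itemize}
Main Theorems \ref{MT1}, \ref{MT2}, and \ref{MT3} address these objectives. Their proofs involve no case-by-case analysis, and do not use the classification of spherical varieties.

\subsection{Analogies}
The following table previews the dictionary between the compact and complex theories. The terms in the second column are defined below.

\vspace{8pt}
\begin{center}
\begin{tabular}{|c|c|}
\hline
\textbf{Compact Lie groups} & \textbf{Complex reductive groups}\\
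\hline
compact multiplicity-free manifold & Delzant $G$-variety $M$\\
\hline
principal face and generic stabilizer & principal datum $\Pi_M$\\
\hline
affine span of the moment polytope & affine subspace $\fa\subset\fz(\fl)$\\
\hline
the orbit space is a polytope & $M\git G\cong\fa/W$\\
\hline
rational facets & rational hyperplanes with multiplicities $m_M$\\
\hline
no further moduli & no further holomorphic moduli; an algebraic $2$-form $\beta$\\
\hline
\end{tabular}
\end{center}
\vspace{8pt}

\subsection{Delzant varieties and their principal data}\label{Subsection: Definitions}
Let $G$ be a connected complex reductive algebraic group with Lie algebra $\fg$. We identify $\fg^*$ with $\fg$ by an invariant non-degenerate symmetric form.

\begin{definition}\label{Definition: Delzant variety}
A \textit{Delzant $G$-variety} is a normal irreducible affine $G$-variety $M$, together with an invariant algebraic symplectic form $\omega$ on its smooth locus $M_{\reg}$ and a moment map $\mu:M\too\fg$, such that
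\begin{itemize}
\item[(i)] general $G$-orbits in $M$ are coisotropic;
\item[(ii)] $\IC[M]^G$ is a finite module over $\IC[\fg]^G$.
\end{itemize}
We call $M$ \textit{graded} if it admits an action of $\IC^\times$ that commutes with $G$ and rescales $\omega$ and $\mu$ by the same non-trivial character.
\end{definition}

Condition (ii) plays the role of compactness. Without it, any affine \'etale cover of an open subset of $M\git G$ would produce another example. It holds for hyperspherical varieties by results of Losev; see \cite{Los-alg} and \cite[Section 3.5]{BZSV}. We write $\pi:M\too M\git G$ for the quotient morphism.

The principal decomposition class of $M_{\reg}$ has the form $G(e+\fz(\fl)_{\gen})$, where $L\subset G$ is a Levi subgroup and $e\in\fl$ is nilpotent. Let $Y$ be a connected component of the symplectic slice $\mu^{-1}(e+\fz(\fl)_{\gen})\cap M_{\reg}$. Write $N\subset G$ for the stabilizer of $Y$, and $K\subset N$ for the kernel of the action on $Y$. The closure of $\mu(Y)-e$ is an affine subspace $\fa\subset\fz(\fl)$. We call
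$$\Pi_M\coloneqq(L,e,\fa,K,N)$$
the \textit{principal datum} of $M$; it is well-defined up to conjugation. The group $K$ is the generic stabilizer. The identity component of $N/K$ is a torus $A$, and its component group $W$ is the \textit{little Weyl group}.

The cocharacter lattice $\Lambda$ of $A$ is a lattice of linear forms on the direction space of $\fa$. A hyperplane $H\subset\fa$ is \textit{rational} if it is the zero set of an affine function $\alpha_H$ whose linear part $\dot\alpha_H$ is a primitive element of $\Lambda$. This determines $\alpha_H$ up to sign. An \textit{arrangement} is a finitely supported function $m$ from the set of rational hyperplanes to $\IZ_{\geq0}$. A \textit{mirror} is the fixed hyperplane of a reflection in $W$.

\subsection{The case of compact Lie groups}
Our model is the following result \cite{Del88,Los-Knop,Kno11}.

\begin{theorem}[Delzant, Losev, Knop]\label{Theorem: Compact}
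Consider compact connected multiplicity-free Hamiltonian manifolds for a compact connected Lie group.
\begin{itemize}
\item[\textup{(i)}] The orbit space of such a manifold is identified with its moment polytope.
\item[\textup{(ii)}] The manifold is determined by its moment polytope and generic stabilizer.
\item[\textup{(iii)}] A polytope and a subgroup arise in this way if and only if, near each vertex, they agree with the data of a smooth affine spherical variety for the corresponding Levi subgroup.
\end{itemize}
\end{theorem}

\subsection{Main results}
Our first result identifies the replacement for the polytope. It is proved by combining Corollary \ref{Corollary: Quotient}, Proposition \ref{Proposition: Types}, and Lemma \ref{Lemma: Localizations}.

\begin{mtheorem}[Analogue of Theorem \ref{Theorem: Compact}(i)]\label{MT1}
Let $M$ be a Delzant $G$-variety.
\begin{itemize}
\item[\textup{(i)}] The group $W$ acts faithfully on $\fa$, and $M\git G\cong\fa/W$.
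\end{itemize}
Let $\wt M$ be the normalization of $M\times_{\fa/W}\fa$, and let $H\subset\fa$ be an irreducible hypersurface.
\begin{itemize}
\item[\textup{(ii)}] The pre-image of $H$ in $\wt M$ is a reduced divisor with at most two components. It is irreducible unless $H$ is one of finitely many rational hyperplanes.
\item[\textup{(iii)}] The morphism $\wt M\too M$ is ramified along all of these components or along none. The first case occurs only if $H$ is a mirror.
\item[\textup{(iv)}] If there are two unramified components, then they meet. At a point of their intersection with general moment, $\wt M$ is \'etale-locally the product of a smooth variety and a surface $xy=t^m$, where $m\geq1$.
\end{itemize}
\end{mtheorem}

Set $m_M(H)\coloneqq m$ in the situation of (iv), and $m_M(H)\coloneqq0$ otherwise. This defines a $W$-invariant arrangement.

In the other direction, Definition \ref{Definition: Principal datum} axiomatizes principal data in elementary Lie-theoretic terms. To a principal datum $\Pi$ and a $W$-invariant arrangement $m$, we attach an explicit affine $G$-variety $\wh M$ and an extension
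$$1\too A\too E_m\too W\too1$$
that acts on it. If $G$ is a torus, then $\wh M$ is the hypertoric variety of $m$. Suppose that $\gamma\in E_m$ lifts a reflection whose mirror has multiplicity zero. Its fixed locus has at most two components with the same moment image as the whole divisor over the mirror, and we call them \textit{axes}. A \textit{Delzant datum} consists of
\begin{itemize}
\item a principal datum $\Pi$ and a $W$-invariant arrangement $m$;
\item a splitting $\sigma:W\too E_m$ and a $\sigma(W)$-stable set $\cB$ of axes of elements of $\sigma(W)$;
\item a closed, $W$-invariant, polynomial $2$-form $\beta$ on $\fa$.
\end{itemize}
Data are equivalent if they differ by conjugation by $G$ and by conjugation of $(\sigma,\cB)$ by $A$; see Definition \ref{Definition: Delzant datum}. For fixed $\Pi$ and $m$, there are finitely many choices of $(\sigma,\cB)$ up to conjugation, as $\mathrm H^1(W,A)$ is finite. The next result appears in the main text as Theorem \ref{Theorem: Classification} and Propositions \ref{Proposition: Holomorphic} and \ref{Proposition: Graded}.

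\begin{mtheorem}[Classification]\label{MT2}
Let $G$ be a connected complex reductive algebraic group.
\begin{itemize}
\item[\textup{(i)}] Isomorphism classes of Delzant $G$-varieties are in bijection with equivalence classes of Delzant data.
\item[\textup{(ii)}] The variety of a datum is obtained from $\wh M/\sigma(W)$ by blowing up the axes in $\cB$, deleting the strict transforms of the divisors over their mirrors, and affinizing.
\item[\textup{(iii)}] Two Delzant varieties whose data differ only in $\beta$ are related by a $G$-equivariant biholomorphism that intertwines the symplectic forms and moment maps.
\item[\textup{(iv)}] If $M$ is graded, then $\beta=0$.
\end{itemize}
\end{mtheorem}

The splitting $\sigma$ can usually be forgotten. Following Losev \cite{Los-fib}, we call $M$ \textit{untwisted} if $M\git G$ is smooth and $\pi$ is smooth outside a subset of codimension two. Given a hyperplane $H\subset\fa$, let $b_M(H)$ be the number of irreducible components of the fiber of $\pi$ over the image of a general point of $H$. Set
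$$\cH_M\coloneqq\{H:b_M(H)>1\}.$$
The following combines Proposition \ref{Proposition: Untwisted}, Theorem \ref{Theorem: Uniqueness}, Corollary \ref{Corollary: Smooth}, and Theorem \ref{Theorem: Parity}.

\begin{mtheorem}[Analogue of Theorem \ref{Theorem: Compact}(ii),(iii)]\label{MT3}
The following statements hold.
\begin{itemize}
\item[\textup{(i)}] Every Delzant variety has an untwisted finite Galois cover that is unramified in codimension one. In particular, $M$ is untwisted if $M_{\reg}$ is simply connected.
\item[\textup{(ii)}] An untwisted Delzant variety is determined by $(\Pi_M,m_M,b_M,\beta)$.
\item[\textup{(iii)}] Two smooth untwisted Delzant varieties are isomorphic as holomorphic Hamiltonian $G$-spaces if and only if their pairs $(\Pi_M,\cH_M)$ are conjugate. If both are graded, then they are in this case isomorphic as Hamiltonian $G$-varieties.
\item[\textup{(iv)}] Suppose that $(\Pi,m)$ comes from an untwisted Delzant variety, and let $H_1,\ldots,H_\ell$ be the mirrors of a set of simple reflections of $W$. Let $m'$ be a $W$-invariant arrangement that vanishes on all mirrors. Then $(\Pi,m')$ comes from an untwisted Delzant variety if and only if
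$$\sum_{H\supset H_i\cap H_j}\big(m'(H)-m(H)\big)\dot\alpha_H\in2\Lambda\quad\text{for all }i\neq j.$$
\end{itemize}
\end{mtheorem}

Part (iii) is the closest analogue of the Delzant conjecture. It applies to simply connected hyperspherical varieties. It also applies to cotangent bundles of smooth affine spherical varieties, which are untwisted \cite{Kno90,Kno94,Los-fib}, and so it decides when two spherical varieties have isomorphic cotangent bundles. If $e=0$, then $\Pi_M$ amounts to the Levi subgroup $L$, a lattice of characters of $L$, the affine space $\fa$, and the group $W\subset N_G(L)/L$.

The classification is simplest for generically free actions. The following is proved in Section \ref{Subsection: Free}.

\begin{corollary}\label{Corollary: Free}
Suppose that $[G,G]$ is simply connected. Let $\ft\subset\fg$ be a Cartan subalgebra with Weyl group $W_G$. Untwisted Delzant $G$-varieties with trivial generic stabilizer and $\IC[M]^G=\IC[\fg]^G$ are classified by pairs $(m,\beta)$. Here $m$ is any $W_G$-invariant arrangement in $\ft$ that vanishes on the root hyperplanes, and $\beta$ is any closed $W_G$-invariant polynomial $2$-form on $\ft$.
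\end{corollary}

\begin{remark}
Our existence theorems produce normal varieties. We do not determine which data yield smooth ones, and we do not treat non-algebraic Stein manifolds.
\end{remark}

\begin{remark}
Several ingredients have antecedents. The space $\fa$ and the group $W$ go back to Knop \cite{Kno90,Kno94} and Losev \cite{Los-alg,Los-fib}, who prove equidimensionality of the invariant moment map and identify its natural target with $\fa/W$ for cotangent bundles and conical varieties. Describing a variety by invariant valuations is the method of Luna--Vust \cite{LV}, and our segments are special polyhedral divisors in the sense of Altmann--Hausen \cite{AH}. Blowing up along mirrors is familiar from regular centralizers \cite{Kno96,BFM} and from the $W$-Hilbert schemes of Bielawski--Foscolo \cite{BF}. The splitting $\sigma$ generalizes the Gelfand--Graev action \cite{GK}, and obstructions to such Weyl group descent occur in Teleman's work \cite{Tel}. The hyperplanes in $\cH_M$ are close relatives of the non-separated divisor of the regular quotient \cite{HLM}. The minimal model program is used for a related finite generation problem by Fu--Liu \cite{FL}. The step that makes a general classification possible is Proposition \ref{Proposition: Vertical}, in which the symplectic volume form is used to locate every divisor of $M$ that does not dominate $M\git G$.
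\end{remark}

\subsection{Organization}
Section \ref{Section: Preliminaries} collects the results that we quote. In Section \ref{Section: Models}, we attach a model space to each principal datum and define Delzant data. Section \ref{Section: Invariants} extracts a Delzant datum from a Delzant variety, and Section \ref{Section: Construction} reverses this process. These two sections prove Main Theorems \ref{MT1} and \ref{MT2}. Section \ref{Section: Untwisted} proves Main Theorem \ref{MT3} and Corollary \ref{Corollary: Free}, and ends with examples.

\section{Preliminaries}\label{Section: Preliminaries}
This section records the principal slice theorem, some rules for orders of differential forms, and two consequences of the minimal model program. All varieties are defined over $\IC$.

\subsection{Principal slices}
We use the sign conventions of \cite{CGL}. In particular, $T^*G=G\times\fg$ has symplectic form $-\dd\langle y,g^{-1}\dd g\rangle$, and left multiplication has moment map $(g,y)\mapsto\Ad_g(y)$. Subscripts denote stabilizers. For a Levi subgroup $L\subset G$, let $\fz(\fl)_{\gen}$ be the set of elements of $\fz(\fl)$ with centralizer $L$. The following is contained in \cite[Main Theorem 1]{CGL}.

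\begin{theorem}\label{Theorem: Principal slice}
Let $M$ be a smooth irreducible Hamiltonian $G$-variety. There exist a Levi subgroup $L$ and a nilpotent element $e\in\fl$, unique up to simultaneous conjugation, for which $\mu^{-1}(G(e+\fz(\fl)_{\gen}))$ is open and dense. The subvariety $\mu^{-1}(e+\fz(\fl)_{\gen})$ is smooth, symplectic, and transverse to the $G$-orbits. The group $[L,L]_e^\circ$ acts trivially on it.
\end{theorem}

We also use Panyushev's theorem that the symplectic form of a nilpotent orbit extends to a regular form on every resolution of its closure \cite{Pan}.

\subsection{Logarithmic orders}
Let $D$ be a prime divisor on a normal variety $V$, with valuation $v$. Choose a uniformizer $t$ and functions $q_i$ that restrict to coordinates at a general point of $D$. Expand a rational differential form $\phi$ in exterior products of $\dd t/t$ and the $\dd q_i$, and let $v(\phi)$ be the least order of a coefficient. This \textit{logarithmic order} depends only on $v$ and $\phi$. It has the following standard properties.
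\begin{itemize}
\item[(L1)] We have $v(\phi\wedge\psi)\geq v(\phi)+v(\psi)$ and $v(\dd f)\geq v(f)$.
\item[(L2)] If $\phi$ is regular along $D$, then $v(\phi)\geq0$, with equality if and only if its pullback to $D$ is non-zero. For a form of top degree, $v(\phi)$ exceeds the usual order of vanishing by one.
\item[(L3)] Let a finite group $\Gamma$ act faithfully on $V$. The subgroup $I$ that fixes $D$ pointwise is cyclic, and its order $k$ is the ramification index of $V\too V/\Gamma$ along $D$. An $I$-eigenform has logarithmic order divisible by $k$ if and only if it is $I$-invariant. A $\Gamma$-invariant form $\phi$ descends to a form of logarithmic order $v(\phi)/k$ along the image of $D$, and it is regular there if it is regular along $D$.
\item[(L4)] Let $\Omega$ be a nowhere vanishing top form on a smooth variety. If $v$ is the valuation of a prime divisor on a birational model and has center $B$, then $v(\Omega)\geq\codim B$. Equality holds exactly when $v$ is the order of vanishing $v_B$ along $B$.
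\end{itemize}
For (L3), one chooses $t$ to be an $I$-eigenfunction and the $q_i$ to be $I$-invariant. For (L4), the inequality follows from (L1), and the case of equality follows by applying the inequality on the blow-up of $B$.

\subsection{Finite generation}
A \textit{volume form} on a normal variety is a nowhere vanishing top form $\Omega$ on its smooth locus. The variety then has canonical singularities if and only if $v(\Omega)>0$ for all exceptional divisors of one, and hence every, resolution. The following standard consequences of \cite[Corollaries 1.3.2 and 1.4.3]{BCHM} are all that we need from the minimal model program.

\begin{theorem}\label{Theorem: BCHM}
Let $V_0$ be an affine variety with canonical singularities and a volume form $\Omega$. Consider a finite, possibly empty, set of exceptional divisorial valuations $v$ over $V_0$ with $v(\Omega)=1$.
\begin{itemize}
\item[\textup{(i)}] There is a projective birational morphism $V\too V_0$ from a normal variety whose exceptional divisors are exactly the given ones.
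\item[\textup{(ii)}] For Weil divisors $D_1,\ldots,D_n$ on any such $V$, the algebra $\bigoplus_{k\in\IZ^n}\mathrm H^0(V,\cO(\sum_ik_iD_i))$ is finitely generated.
\end{itemize}
\end{theorem}

\section{Models attached to a principal datum}\label{Section: Models}
We now construct a smooth Hamiltonian variety from a principal datum. Its birational automorphisms supply the valuations, the extension $E_m$, and the axes that enter the definition of a Delzant datum.

\subsection{Principal data}

\begin{definition}\label{Definition: Principal datum}
A \textit{principal datum} is a tuple $\Pi=(L,e,\fa,K,N)$, where $L\subset G$ is a Levi subgroup, $e\in\fl$ is nilpotent, and the following conditions hold.
\begin{itemize}
\item[(i)] $K$ and $N$ are closed subgroups with $[L,L]_e^\circ\subset K\subset L_e$ and $L_e^\circ\subset N\subset N_G(L)_e$, and $K$ is a normal subgroup of $N$.
\item[(ii)] $\fa\subset\fz(\fl)$ is an $N$-stable affine subspace that is parallel to $\fz(\fl)\cap\fk^\perp$ and meets $\fz(\fl)_{\gen}$.
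\item[(iii)] Setting $N_0\coloneqq KL_e^\circ$, the finite group $W\coloneqq N/N_0$ acts faithfully on $\fa$.
\end{itemize}
\end{definition}

Since $\fl_e=\fz(\fl)\oplus[\fl,\fl]_e$, the group $A\coloneqq N_0/K$ is a torus. Its Lie algebra is $W$-equivariantly identified with the space of constant $1$-forms on $\fa$, and we write $\dd\xi$ for the form given by $\xi\in\Lie(A)$. Set $r\coloneqq\dim A=\dim\fa$ and $\fa^\circ\coloneqq\fa\cap\fz(\fl)_{\gen}$. A \textit{hypersurface} will always mean an irreducible hypersurface $H\subset\fa$, and $f_H$ denotes an irreducible equation for it. We put $\dot\alpha_H\coloneqq0$ if $H$ is not a rational hyperplane.

\subsection{The induced model}\label{Subsection: Model}
Nothing in this subsection uses Definition \ref{Definition: Principal datum}(iii).

Let $X$ be the normalization of $\ol{Le}$ in the function field of its finite cover $L/N_0$. The complement of $L/N_0$ in $X$ has codimension at least two. The symplectic form $\omega_X$ pulled back from $Le$ is regular on every resolution of $X$, by Panyushev's theorem. The torus $\ol A\coloneqq L/K[L,L]$ is a quotient of $A$ by a finite group, and $L/K\too L/N_0\times\ol A$ is a finite covering. The form $-\dd\langle a+e,l^{-1}\dd l\rangle$ on $L\times\fa$ descends to the symplectic form
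\begin{equation}\label{Equation: Levi form}
\omega_X-\sum_{j=1}^r\dd\xi_j\wedge\frac{\dd\chi_j}{\chi_j}
\end{equation}
on $L/K\times\fa$, where the $\chi_j$ form a basis of characters of $\ol A$ and the $\xi_j\in\Lie(A)$ form the dual basis.

Choose a parabolic subgroup $P=LU$ with unipotent radical $U$. Reducing $T^*G\times(L/K\times\fa)$ by the free action of $P$ gives the smooth Hamiltonian $G$-variety
$$M_P\coloneqq G\times_{KU}(e+\fa+\fu),\qquad\mu([g:y])=\Ad_g(y).$$
Its symplectic form $\omega_0$ is induced by $-\dd\langle y,g^{-1}\dd g\rangle$. The projection $M_P\too\fa$ is smooth with irreducible fibers. For $a\in\fa^\circ$, the group $U$ acts simply transitively on $a+e+\fu$. The part of $M_P$ over $\fa^\circ$ is therefore $G/K\times\fa^\circ$, and it does not depend on $P$.

The torus $A$ acts freely on $M_P$ by $t\cdot[g:y]\coloneqq[gt:\Ad_t^{-1}(y)]$, and the projection to $\fa$ is a moment map for this action. The quotient $Q_P\coloneqq M_P/A$ is open in
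$$\ol Q_P\coloneqq G\times_P\big(\fp\times_{\fl}(\fa\times X)\big),$$
with complement of codimension at least two. The variety $\ol Q_P$ is projective over $\fg$. It is covered by open subsets isomorphic over $\fa$ to
\begin{equation}\label{Equation: Charts}
\IC^{2\dim U}\times X\times\fa.
\end{equation}
We set
$$\IF\coloneqq\IC(G/K\times\fa),\qquad\IK\coloneqq\IF^A,\qquad\cR\coloneqq\IC[G/K]\otimes\IC(\fa),\qquad Q\coloneqq\Spec\IC[\ol Q_P].$$
Let $z_1,\ldots,z_r\in\IF$ be $A$-eigenfunctions whose weights form a basis of the character lattice. The span of all eigenfunctions is the Laurent polynomial ring $\IK[z^{\pm1}]$, and it contains $\cR$.

\begin{lemma}\label{Lemma: Model}
Let $\Omega$ be the top exterior power of $\omega_0$.
\begin{itemize}
\item[\textup{(i)}] We have $\Omega=\eta\wedge\frac{\dd z_1}{z_1}\wedge\cdots\wedge\frac{\dd z_r}{z_r}$ for a volume form $\eta$ on $\ol Q_P$.
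\item[\textup{(ii)}] If $\beta$ is a rational $2$-form on $\fa$, or on a finite cover of $\fa$, then $\omega_0+\beta$ has top power $\Omega$.
\item[\textup{(iii)}] The algebra $\IC[Q]$ is the integral closure of the image of $\IC[\fg]$ in $\IK$. In particular, $Q$ does not depend on $P$. The morphism $\ol Q_P\too Q$ is birational, contracts no divisor, and is an isomorphism over $\fa^\circ$.
\item[\textup{(iv)}] The variety $Q$ has canonical singularities. The pre-image $Q_H\subset Q$ of a hypersurface $H$ is a reduced prime divisor.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) holds because $\Omega$ is an $A$-invariant volume form on a principal $A$-bundle. For (ii), the endomorphism $\omega_0^{-1}\beta$ of the tangent bundle has image tangent to the $A$-orbits, and it vanishes on such vectors. It is therefore nilpotent, and the Pfaffian of $\omega_0+t\beta$ does not depend on $t$.

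The morphism $\ol Q_P\too\fg$ is projective and generically finite onto its image, so $Q$ is its Stein factorization. The part of $\ol Q_P$ over $\fa^\circ$ is the affine variety $G\times_L(\fa^\circ\times X)$, and hence maps isomorphically to the corresponding part of $Q$. The divisor of $f_H$ on $\ol Q_P$ is reduced and irreducible. Its image is the zero set of $f_H$ in $Q$, so it is not contracted. This proves (iii) and the claim about $Q_H$. Finally, $\ol Q_P$ has canonical singularities by \eqref{Equation: Charts}, and $\eta$ is also a volume form on $Q$.
\end{proof}

\subsection{Translations and valuations}
Let $\cT$ be the group of rational maps from $\fa$ to $A$. Both $\cT$ and $N$ act birationally on $M_P$, by
$$c\cdot(gK,a)\coloneqq(gc(a)K,a)\quad\text{and}\quad n\cdot(gK,a)\coloneqq(gn^{-1}K,\Ad_n(a)).$$
We refer to elements of $\cT$ as \textit{translations}. The two groups generate an extension $\cE$ of $W$ by $\cT$. It commutes with $G$, preserves $\mu$, and acts on $Q$ through $W$. The group $N$ preserves $\omega_0$. For $\xi\in\Lambda$ and $f\in\IC(\fa)^\times$, the translation $c=\xi(f)$ satisfies
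\begin{equation}\label{Equation: Translation}
c^*\omega_0=\omega_0-\dd\xi\wedge\frac{\dd f}{f}.
\end{equation}
It follows from Lemma \ref{Lemma: Model}(ii) that $\cE$ preserves $\Omega$. For a rational hyperplane with equation $\alpha=\pm\alpha_H$, the translation
$$\tau_\alpha\coloneqq\dot\alpha(\alpha)$$
preserves $\omega_0$. Let $\cT_0\subset\cT$ be the subgroup generated by $A$ and all the $\tau_\alpha$.

We say that a divisorial valuation $v:\IF^\times\too\IZ$ \textit{lies over $Q_H$} if it restricts to $\ord_{Q_H}$ on $\IK$. An example is the valuation $v_H$ of the pre-image of $H$ in $M_P$. The eigenfunctions of a given weight $\chi$ form a line over $\IK$. For each $v$ over $Q_H$, there is therefore a unique $\xi\in\Lambda$ such that
$$v(\phi_\chi)=v_H(\phi_\chi)+\langle\xi,\chi\rangle$$
for all $\chi$ and all eigenfunctions $\phi_\chi$ of weight $\chi$. We call $\xi$ the \textit{position} of $v$. The \textit{Gauss valuation} $v_{H,\xi}$ is the valuation of position $\xi$ defined by
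$$v_{H,\xi}\Big(\sum_\chi\phi_\chi\Big)\coloneqq\min_\chi\big(v_H(\phi_\chi)+\langle\xi,\chi\rangle\big).$$
Every $v$ of position $\xi$ satisfies $v\geq v_{H,\xi}$ on $\IK[z^{\pm1}]$. A valuation of position zero has a center on $M_P$, and this center dominates $Q_H$.

The set of Gauss valuations does not depend on $P$, and is permuted by $\cE$. An element of $\cE$ over $w\in W$ acts on positions by an affine map with linear part $w$. The translation $\xi(f_H)$ adds $\xi$ to positions over $Q_H$, and does not change positions over other hypersurfaces.

\begin{lemma}\label{Lemma: Residue}
Let $v$ be a divisorial valuation over $Q_H$ with position $\xi$, and let $\beta$ be a rational $2$-form on $\fa$. Then $\omega_0+\beta$ is regular along $v$ if and only if $\beta-\dd\xi\wedge\dd f_H/f_H$ is regular along $H$. The form $\dd\xi\wedge\dd f_H/f_H$ is regular along $H$ if and only if $\xi\in\IZ\dot\alpha_H$.
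\end{lemma}

\begin{proof}
By \eqref{Equation: Translation}, we may translate and assume that $\xi=0$ in the first claim. Then $\omega_0$ is regular along $v$. The divisor of $v$ dominates $H$ and $v(f_H)=1$, so the projection to $\fa$ is smooth at its general point. Hence $\beta$ is regular along $v$ if and only if it is regular along $H$. For the second claim, $\dd\xi\wedge\dd f_H$ vanishes at all points of $H$ exactly when $\dd\xi$ pulls back to zero on $H$.
\end{proof}

\subsection{The extension attached to an arrangement}
Let $m$ be an arrangement, extended by zero to all hypersurfaces. An \textit{$m$-system} is a set of Gauss valuations of the form
$$\cV=\bigcup_H\big\{v_{H,\xi_H},\ v_{H,\xi_H+m(H)\dot\alpha_H}\big\},$$
where $\xi_H\in\IZ\dot\alpha_H$ is zero for all but finitely many $H$. It consists of the endpoints of a segment of length $m(H)$ for each $H$. The \textit{standard} $m$-system has $\xi_H=0$ for all $H$; it depends on $P$ and on the signs of the $\alpha_H$.

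\begin{proposition}\label{Proposition: Extension}
The notion of an $m$-system does not depend on $P$. The group $\cT_0$ acts transitively on $m$-systems, and the stabilizer in $\cT$ of an $m$-system is $A$. If $m$ is $W$-invariant, then the stabilizer $E_m\subset\cE$ of an $m$-system is an extension of $W$ by $A$, and it preserves $\omega_0$.
\end{proposition}

\begin{proof}
By Lemma \ref{Lemma: Residue}, the valuations $v_{H,\xi}$ with $\xi\in\IZ\dot\alpha_H$ are the Gauss valuations along which $\omega_0$ is regular. Moreover, $v_H$ is independent of $P$ if $H$ meets $\fa^\circ$. This proves the first claim. It also shows that $N$ permutes the $m$-systems when $m$ is invariant. Transitivity follows from the effect of the $\tau_\alpha$ on positions. A translation that preserves an $m$-system has no zeros or poles on $\fa$, and so is constant. Each element of $N$ can now be corrected by an element of $\cT_0$ so as to lie in $E_m$. Thus $E_m\too W$ is surjective with kernel $A$, and $E_m\subset\cT_0N$.
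\end{proof}

\subsection{Axes and Delzant data}
Let $m$ be $W$-invariant. Suppose that $\gamma\in E_m$ lifts a reflection $s$ whose mirror $H$ has $m(H)=0$. After a translation, we may assume that our $m$-system is standard. Then $\gamma$ fixes $v_H$, so it preserves the ring $\{\phi\in\IK[z^{\pm1}]:v_H(\phi)\geq0\}$. In other words, $\gamma$ acts regularly on the part of $M_P$ over some open subset of $Q_P$ that meets $Q_H$. An \textit{axis} of $\gamma$ is an irreducible component of its fixed locus that dominates $Q_H$. We identify an axis $B$ with the valuation $v_B$, which does not depend on the choices made.

\begin{lemma}\label{Lemma: Axes}
Suppose that $\gamma$ has an axis $B$.
\begin{itemize}
\item[\textup{(i)}] We have $\gamma^2=1$. The axes of $\gamma$ are smooth, disjoint, and of codimension two. Their valuations are $G$-invariant and lie over $Q_H$.
\item[\textup{(ii)}] There are at most two axes. If there are two, then each has connected general fiber over $Q_H$.
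\item[\textup{(iii)}] Let $\gamma'\in E_m$ be a lift of $s$ with an axis $B'$. The set of $t\in A$ with $t\gamma t^{-1}=\gamma'$ and $tB=B'$ contains a coset of $(A^s)^\circ$.
\end{itemize}
\end{lemma}

\begin{proof}
The element $\gamma^2\in A$ has a fixed point, so it is trivial. The fixed locus of $\gamma$ is therefore smooth. Since $\gamma(tp)=s(t)\gamma(p)$, the fixed points over a general point of $Q_H$ form one orbit of $A^s$. This group has codimension one in $A$. It has at most two components, because the image of $1-s$ on the character lattice contains twice every character that $s$ negates. The connected group $G$ commutes with $\gamma$, and so fixes each $v_B$. We have $v_B(f_H)=1$ because $M_P\too\fa$ is smooth. This proves (i) and (ii).

For (iii), choose $p\in B$ and $p'\in B'$ over the same general point of $Q_H$, and write $p'=tp$. The elements $t\gamma t^{-1}$ and $\gamma'$ fix $p'$ and differ by an element of $A$, so they are equal. The axes $tB$ and $B'$ meet, so they are equal. Finally, $(A^s)^\circ$ commutes with $\gamma$ and preserves $B$.
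\end{proof}

\begin{definition}\label{Definition: Delzant datum}
A \textit{Delzant datum} consists of a principal datum $\Pi$, a $W$-invariant arrangement $m$ together with an $m$-system $\cV$, and
\begin{itemize}
\item[(i)] a homomorphism $\sigma:W\too E_m$ that splits the extension;
\item[(ii)] a $\sigma(W)$-stable set $\cB$ of axes of the elements $\sigma(s)$, where $s$ runs over the reflections whose mirrors have multiplicity zero;
\item[(iii)] a closed, $W$-invariant, polynomial $2$-form $\beta$ on $\fa$.
\end{itemize}
Two data are \textit{equivalent} if they differ by conjugation by $G$ and by the action of $\cT_0$ on $(\cV,\sigma,\cB)$. We write $\cB_H$ for the set of members of $\cB$ over $Q_H$.
\end{definition}

By Proposition \ref{Proposition: Extension}, one may always take $\cV$ to be standard. The pair $(\sigma,\cB)$ is then determined up to conjugation by $A$. This recovers the description in the introduction.

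\section{The Delzant datum of a Delzant variety}\label{Section: Invariants}
Throughout this section, $M$ is a Delzant $G$-variety. We first describe $M$ birationally. We then determine its invariant divisors, and use them to recover $\IC[M]$.

\subsection{The birational model}
Apply Theorem \ref{Theorem: Principal slice} to $M_{\reg}$, and define $Y$ and $\Pi_M=(L,e,\fa,K,N)$ as in Section \ref{Subsection: Definitions}. By uniqueness of the Jordan decomposition, an element of $G$ that carries one point of the slice to another lies in $N_G(L)_e$. Every component of the slice has open saturation. It follows that $N_G(L)_e$ permutes the components transitively, that $\Pi_M$ is well-defined up to conjugation, and that $G\times_NY\too M$ is birational.

\begin{proposition}\label{Proposition: Birational}
The tuple $\Pi_M$ satisfies Definition \ref{Definition: Principal datum}\textup{(i),(ii)}. There are a normal irreducible finite cover $\fa'\too\fa$ with a faithful action of $W$, and a $G$-equivariant birational identification of $G\times_{N_0}Y$ with $G/K\times\fa'$, with the following properties.
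\begin{itemize}
\item[\textup{(i)}] The field $\IC(G/K\times\fa')$ is a Galois extension of $\IC(M)$ with group $W$.
\item[\textup{(ii)}] The moment map pulls back to that of $M_P$, and $\omega$ pulls back to $\omega_0+\beta$ for a closed rational $2$-form $\beta$ on $\fa'$.
\item[\textup{(iii)}] We have $M\git G=\fa'/W$.
\end{itemize}
\end{proposition}

\begin{proof}
Condition (i) of Definition \ref{Definition: Principal datum} follows from Theorem \ref{Theorem: Principal slice}. The torus $A$ acts effectively on $Y$, and hence generically freely. The moment map of this action is generically submersive, while the components of $\mu$ along $\fk$ are constant on $Y$. This gives Condition (ii).

At a general point $p\in Y$, the fiber of $\mu$ has dimension $\dim Y-r$. Its tangent space is the symplectic orthogonal of $T_p(Gp)$, and meets $T_p(Gp)$ in $T_p(Ap)$. As $Gp$ is coisotropic, we have $\dim Y=2r$. Thus $\IC(Y)^A$ is a finite extension of $\IC(\fa)$. Let $\fa'$ be the normalization of $\fa$ in this field. By Hilbert's Theorem 90, $Y$ has a rational section over $\fa'$. Such a section identifies $Y$ birationally with $A\times\fa'$, and $G\times_{N_0}Y$ with $G/K\times\fa'$.

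Suppose that $n\in N$ acts trivially on $\fa'$. It then centralizes $A$, and acts on $Y$ by a rational map from $\fa'$ to $A$. A power of this map is constant, so the map is constant and $n\in N_0$. Hence $W$ acts faithfully on $\fa'$.

The group $W$ acts freely on $G\times_{N_0}Y$ by $n\cdot[g:y]=[gn^{-1}:ny]$, with quotient $G\times_NY$. This proves (i). The invariant forms $\omega$ and $\omega_0$ have the same moment map. Their difference is therefore basic for the $G$-action, which proves (ii). Finally, $\IC[\fa']^W$ is the integral closure of the image of $\IC[\fg]^G$ in $\IC(M)^G$. It is contained in $\IC[M]^G$ by normality, and equals it by Definition \ref{Definition: Delzant variety}(ii).
\end{proof}

Let $\wt M$ be the normalization of $M$ in $\IC(G/K\times\fa')$. It is an affine $(G\times W)$-variety with $\wt M/W=M$ and $\wt M\git G=\fa'$. We call a prime divisor of $\wt M$ \textit{horizontal} if it dominates $\fa$, and \textit{vertical} otherwise.

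\subsection{Vertical divisors}
The next result rests on the fact that $\Omega$ has logarithmic order one along every divisor of $M$. Each equation of the image of a divisor in $\fa$ turns out to use up this entire amount.

\begin{proposition}\label{Proposition: Vertical}
Let $D\subset\wt M$ be a vertical prime divisor with valuation $v$. Let $I\subset W$ be the subgroup that fixes $D$ pointwise, and set $k\coloneqq|I|$.
\begin{itemize}
\item[\textup{(i)}] The closure of the image of $D$ in $\fa$ is a hypersurface $H$, and $v$ restricts to $\ord_{Q_H}$ on $\IK$.
\item[\textup{(ii)}] Either $k=1$, or $k=2$ and $I$ is generated by a reflection with mirror $H$. In both cases, $v(\Omega)=k$.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma \ref{Lemma: Model}(ii), $\Omega$ is the pullback of a volume form on $M$. Hence $v(\Omega)=k$ by (L3).

Let $H$ be the closure of the image of $D$, and let $c\geq1$ be its codimension. The cyclic group $I$ fixes $H$ pointwise. Choose $I$-eigenfunctions $f_1,\ldots,f_r\in\IC[\fa]$ that are coordinates at a general point of $H$, such that $f_1,\ldots,f_c$ vanish on $H$.

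The forms $\dd z_j/z_j$ are the components of a rational connection form for the action of $A$, and have non-negative logarithmic order. Averaging over $I$ gives an $I$-equivariant connection form $\theta$ with the same property. It takes values in $\Lie(A)$, the space of constant $1$-forms on $\fa$. We may therefore write $\theta=\sum_j\theta_j\otimes\dd f_j$ with $v(\theta_j)\geq0$. Each $\theta_j$ is an $I$-eigenform whose character is inverse to that of $f_j$. The form $\dd f_j\wedge\theta_j$ is thus $I$-invariant. For $j\leq c$, its logarithmic order is at least $v(f_j)>0$. It follows from (L3) that
\begin{equation}\label{Equation: Each pair}
v(\dd f_j\wedge\theta_j)\geq k\quad\text{for }j\leq c.
\end{equation}

The valuation $v$ has a center on $\ol Q_P$, since this variety is projective over $\fg$. Choose a chart \eqref{Equation: Charts} that meets the center. Let $S$ be a resolution of $\IC^{2\dim U}\times X$, and let $\nu$ be the regular top form on $S$ induced by a volume form. Then $v$ has a center on $S\times\fa$, on which
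$$\eta'\coloneqq\nu\wedge\dd f_{c+1}\wedge\cdots\wedge\dd f_r$$
is regular. The formula in Lemma \ref{Lemma: Model}(i) holds with any connection form in place of $(\dd z_j/z_j)_j$. Up to a function of order zero, we conclude that
$$\Omega=\bigwedge_{j\leq c}(\dd f_j\wedge\theta_j)\wedge\eta'\wedge\bigwedge_{j>c}\theta_j.$$
Together with \eqref{Equation: Each pair}, this gives
$$k=v(\Omega)\geq\sum_{j\leq c}v(\dd f_j\wedge\theta_j)+v(\eta')\geq ck+v(\eta').$$
Since $v(\eta')\geq0$, we must have $c=1$, $v(\eta')=0$, and $v(f_1)\leq k$. By (L2), the pullback of $\eta'$ to $D$ is non-zero. Its degree is the dimension of $S\times H$. Hence $D$ dominates $S\times H$, and so it dominates $Q_H$.

Suppose that $n\in N$ represents an element of $I$ that acts trivially on $\fa$. Then $n\in L_e$, and $n$ acts regularly on $Q_P=G\times_{N_0U}(e+\fa+\fu)$ by $[g:y]\mapsto[gn^{-1}:\Ad_n(y)]$. This map fixes the general point of $Q_H$, which forces $n\in N_0$. Thus $I$ acts faithfully on $\fa$. It fixes a hypersurface pointwise and preserves $\Lambda$, so it is trivial or generated by a reflection of order two. If $k=2$, then $f_1$ is not $I$-invariant, and $v(f_1)$ is odd by (L3). In both cases $v(f_1)=1$, and $v$ restricts to $\ord_{Q_H}$.
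\end{proof}

\begin{corollary}\label{Corollary: Quotient}
We have $\fa'=\fa$. In particular, $\Pi_M$ is a principal datum, $M\git G=\fa/W$, and $\wt M$ is the normalization of $M\times_{\fa/W}\fa$.
\end{corollary}

\begin{proof}
The quotient morphism $\wt M\too\fa'$ is surjective, so each prime divisor of $\fa'$ is dominated by a vertical divisor. Proposition \ref{Proposition: Vertical} shows that $f_H$ has order one along the latter. Hence $\fa'\too\fa$ is unramified in codimension one. It is \'etale by purity of the branch locus, and is an isomorphism because $\fa$ is simply connected. The remaining claims follow from Proposition \ref{Proposition: Birational}.
\end{proof}

We now have $\IC(\wt M)=\IF$, and the action of $W$ on $\wt M$ is given by a splitting $\sigma:W\too\cE$. Changing the rational section of $Y$ changes this identification by a translation. By equivariance, $\wt M$ contains $G/K\times\fa^{\circ\circ}$ as an open subset for some dense affine open subset $\fa^{\circ\circ}\subset\fa^\circ$.

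\subsection{Horizontal divisors}

\begin{proposition}\label{Proposition: Horizontal}
No horizontal prime divisor of $\wt M$ is $G$-stable. Consequently,
$$\IC[\wt M]=\{\phi\in\cR:\ord_D(\phi)\geq0\text{ for all vertical prime divisors }D\}.$$
\end{proposition}

\begin{proof}
By normality and Lemma \ref{Lemma: Model}(iii), there is a morphism $\wt M\too Q$. The part of $Q$ over $\fa^{\circ\circ}$ is $G\times_L(\fa^{\circ\circ}\times X)$. The corresponding part of $\wt M$ is therefore $G\times_LF$, where $F$ is a normal affine $L$-variety that maps to $\fa^{\circ\circ}\times X$ and contains $L/K\times\fa^{\circ\circ}$ as a dense open subset. After shrinking $\fa^{\circ\circ}$, we may assume that every divisor in the complement dominates $\fa$.

Let $D\subset F$ be such a divisor. The forms $\omega$ and $\beta$ are regular along $G\times_LD$, so $\omega_0$ is as well. Its restriction to $F$ is \eqref{Equation: Levi form}. The term $\omega_X$ is regular along $D$, because $F\too X$ lifts to a resolution of $X$ near the general point of $D$. Taking the residue of the other term shows that $\sum_j\ord_D(\chi_j)\,\dd\xi_j$ pulls back to zero on $D$. Since $D$ dominates $\fa$, we get $\ord_D(\chi_j)=0$ for all $j$.

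The $\chi_j$ are thus invertible on $F$, and we obtain a morphism $F\too X\times\ol A\times\fa^{\circ\circ}$. Let $F'$ be the normalization of the target in $\IC(F)$. It contains $L/K\times\fa^{\circ\circ}$ with complement of codimension at least two. Hence
$$\IC[F']\subset\IC[F]\subset\IC[L/K\times\fa^{\circ\circ}]=\IC[F'].$$
It follows that $F=F'$, and that no divisor $D$ exists. Every horizontal divisor of $\wt M$ therefore meets $G/K\times\fa^{\circ\circ}$. The formula now follows from normality.
\end{proof}

\subsection{The divisors over a hypersurface}
By Proposition \ref{Proposition: Vertical}, each vertical divisor lies over some $Q_H$ and has a position.

\begin{proposition}\label{Proposition: Types}
For each hypersurface $H$, exactly one of the following holds.
\begin{itemize}
\item[\textup{(a)}] The divisors of $\wt M$ over $H$ are unramified over $M$. Their valuations are $v_{H,\xi}$ and $v_{H,\xi+m(H)\dot\alpha_H}$, for some $\xi\in\Lambda$ and $m(H)\geq0$.
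\item[\textup{(b)}] $H$ is the mirror of a reflection $s$, and the divisors over $H$ are ramified and have a common position. After this position is translated to zero, their valuations are of the form $v_B$, where $B$ is a component of the fixed locus of $\sigma(s)$ that dominates $Q_H$.
\end{itemize}
For all but finitely many $H$, the only valuation is $v_H$.
\end{proposition}

\begin{proof}
There is at least one divisor over $H$, since $\wt M\too\fa$ is surjective. Let $v$ be its valuation, and translate its position to zero. Then $v$ has a center $B$ on the smooth variety $M_P$, and $v(\Omega)=k$. If $k=1$, then (L4) gives $v=v_H$. If $k=2$, then (L4) shows that $B$ has codimension two and $v=v_B$. In this case $\sigma(s)$ fixes $v$, so it fixes the Gauss valuation $v_H$ of the same position. It therefore acts regularly over the general point of $Q_H$, and it fixes $B$ pointwise. Its fixed locus has codimension at least two there, because $s$ acts non-trivially on $A$. Hence $B$ is a component of this fixed locus.

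The form $\omega=\omega_0+\beta$ is regular along every divisor of $\wt M$. By Lemma \ref{Lemma: Residue}, the positions of any two divisors over $H$ differ by an element of $\IZ\dot\alpha_H$.

We next use the fact that $\wt M$ is affine. If a prime divisor $D$ is distinct from $D'$ and $D''$, then some regular function vanishes on $D'\cup D''$ but not on $D$. The inequality
\begin{equation}\label{Equation: Redundant}
\ord_D\geq\min(\ord_{D'},\ord_{D''})
\end{equation}
therefore cannot hold on all of $\cR$. On the other hand, $v_{H,\xi}(\phi)$ is a concave function of $\xi$ for each $\phi\in\cR$. If all divisors over $H$ are unramified, then their valuations are Gauss valuations with collinear positions. Three of them would give \eqref{Equation: Redundant}, so (a) holds.

Suppose instead that some divisor $D$ over $H$ is ramified, with position $\xi$ and reflection $s$. Let $D'$ be another divisor over $H$, with position $\xi'$. Since $s\dot\alpha_H=-\dot\alpha_H$, the divisor $D''\coloneqq\sigma(s)D'$ has position $2\xi-\xi'$. If $D'$ were unramified, then
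$$\ord_D\geq v_{H,\xi}\geq\min(v_{H,\xi'},v_{H,2\xi-\xi'})$$
would be an instance of \eqref{Equation: Redundant}. Thus $D'$ is ramified. As $s$ is the only reflection in $W$ with mirror $H$, we have $D''=D'$ and $\xi'=\xi$. Hence (b) holds. The last claim follows because only finitely many divisors of $\wt M$ miss $G/K\times\fa^{\circ\circ}$.
\end{proof}

Set $m(H)\coloneqq0$ in case (b), and also whenever $H$ is not a rational hyperplane. We can now assemble the invariants of $M$.

\begin{theorem}\label{Theorem: Datum}
The variety $M$ determines an equivalence class of Delzant data, and is determined by it up to isomorphism.
\end{theorem}

\begin{proof}
Let $\cV$ be the set of Gauss valuations that have the same positions as the vertical divisors. We may change the rational section by a product of translations $\xi(f_H)$ so that $\cV$ becomes an $m$-system. By Proposition \ref{Proposition: Extension}, the sections with this property form one orbit of $\cT_0$. For such a section, Lemma \ref{Lemma: Residue} shows that $\beta$ is regular along every hypersurface, and so is polynomial.

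The group $\sigma(W)$ permutes the vertical divisors, and hence preserves $\cV$. It follows that $m$ is $W$-invariant and that $\sigma$ takes values in $E_m$. Since $\sigma(W)$ preserves both $\omega$ and $\omega_0$, the form $\beta$ is $W$-invariant. Let $\cB$ be the set of valuations of the ramified divisors; these are axes by Proposition \ref{Proposition: Types}. We obtain a Delzant datum, whose equivalence class is independent of all choices. Proposition \ref{Proposition: Horizontal} recovers $\IC[\wt M]$ from it. It therefore also recovers $\IC[M]=\IC[\wt M]^{\sigma(W)}$, together with $\mu$ and $\omega=\omega_0+\beta$.
\end{proof}

\section{The Delzant variety of a Delzant datum}\label{Section: Construction}
We now show that every Delzant datum occurs, and then examine the role of $\beta$. Fix a Delzant datum, and assume that its $m$-system $\cV$ is standard.

\subsection{The coordinate ring}
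Let $\cV_{\cB}$ be the result of replacing $v_H\in\cV$ with the members of $\cB_H$, whenever $\cB_H\neq\emptyset$. Define
$$\wh R\coloneqq\{\phi\in\cR:v(\phi)\geq0\text{ for all }v\in\cV\},\qquad\wt R\coloneqq\{\phi\in\cR:v(\phi)\geq0\text{ for all }v\in\cV_{\cB}\},$$
and $R\coloneqq\wt R^{\sigma(W)}$. These are integrally closed, $G$-stable subalgebras of $\cR$, and the first two contain $\IC[Q]$. In terms of weights for $A$, we have
\begin{equation}\label{Equation: Hat ring}
\wh R=\bigoplus_\chi p_\chi\,\IC[M_P]_\chi,\qquad p_\chi\coloneqq\prod_H\alpha_H^{\,m(H)\max(0,-\langle\dot\alpha_H,\chi\rangle)}.
\end{equation}
The following lemma also applies to $\wh R$, as one may take $\cB=\emptyset$.

\begin{lemma}\label{Lemma: Localizations}
Let $E\subset Q$ be a prime divisor with local ring $\cO$, and choose the $z_j$ to trivialize $M_P$ near the general point of $E$. The localization $\wt R\otimes_{\IC[Q]}\cO$ is equal to
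\begin{itemize}
\item[\textup{(i)}] $\cO[z_1,\alpha_H^{m(H)}/z_1,z_2^{\pm1},\ldots,z_r^{\pm1}]$, if $E=Q_H$ and $m(H)>0$, where the weights of the $z_j$ are chosen to pair with $\dot\alpha_H$ as $1,0,\ldots,0$;
\item[\textup{(ii)}] $\cO[z^{\pm1}][h/\alpha_H]$, if $E=Q_H$ and $\cB_H\neq\emptyset$, where $h\in\cO[z^{\pm1}]$ lifts a reduced equation in $\IC(E)[z^{\pm1}]$ for the union of the axes in $\cB_H$;
\item[\textup{(iii)}] $\cO[z^{\pm1}]$ in all other cases.
\end{itemize}
If $\wt R$ is finitely generated, then every prime divisor of $\Spec\wt R$ appears in one of these localizations. In particular, the valuations of its vertical divisors are exactly the members of $\cV_{\cB}$.
\end{lemma}

\begin{proof}
Write $R_E$ for the ring listed in the relevant case. It is normal, and becomes $\IK[z^{\pm1}]$ after a uniformizer of $\cO$ is inverted. If $E=Q_H$, then its divisors over $E$ have as valuations exactly the members of $\cV_{\cB}$ over $Q_H$. For (ii), this holds because $R_E$ is the chart of the blow-up of the axes on which $\alpha_H$ generates the exceptional ideal. The intersection of the rings $R_E$ over all $E$ that dominate $\fa$ is $\cR$. Hence $\wt R=\bigcap_ER_E$.

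An element of $R_E$ lies in $R_{E'}$ for all but finitely many $E'$. Multiplying it by a function on $Q$ that vanishes to high order on these $E'$, and not on $E$, gives an element of $\wt R$. Thus $R_E$ is the localization of $\wt R$. Finally, suppose that a prime divisor $D$ appeared in none of the localizations. A rational function with a pole along $D$ and no other poles would lie in every $R_E$ but not in $\wt R$, which is impossible.
\end{proof}

\begin{proposition}\label{Proposition: Finite generation}
The algebras $\wh R$, $R$, and $\wt R$ are finitely generated.
\end{proposition}

\begin{proof}
By Lemma \ref{Lemma: Model}, the varieties $Q_P$ and $Q$ agree in codimension one. The algebra $\IC[M_P]$ therefore has the form in Theorem \ref{Theorem: BCHM}(ii) with $V=V_0=Q$, and is finitely generated. The character lattice of $A$ is covered by finitely many rational polyhedral cones, on each of which $\chi\mapsto p_\chi$ is multiplicative. By \eqref{Equation: Hat ring}, the part of $\wh R$ with weights in such a cone is isomorphic to the corresponding part of $\IC[M_P]$. The latter is finitely generated by Gordan's lemma. Hence $\wh R$ is finitely generated.

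Set $\wh M\coloneqq\Spec\wh R$. Translations preserve $\Omega$, so Lemma \ref{Lemma: Localizations} shows that $\Omega$ is a volume form on $\wh M$. Choose a resolution of $\wh M$ that is an isomorphism over the smooth locus, and let $v$ be the valuation of an exceptional divisor. This divisor does not dominate $Q$, because $\wh M$ is smooth over the general point of $Q$. As $\eta$ is a regular top form on a resolution of $Q$, (L2) gives $v(\eta)>0$. Lemma \ref{Lemma: Model}(i) and (L1) now give $v(\Omega)>0$. Thus $\wh M$ has canonical singularities.

The group $\sigma(W)$ preserves $\Omega$. By (L3), $\wh M\too V_0\coloneqq\wh M/\sigma(W)$ is unramified in codimension one, and $V_0$ has canonical singularities and volume form $\Omega$. Let $B\in\cB$ be an axis of $\sigma(s)$. We have $v_B(\Omega)=2$. The involution $\sigma(s)$ acts by $-1$ on the normal bundle of $B$, so it fixes the exceptional divisor pointwise. It follows from (L3) that the ramification index of $v_B$ is exactly two, and that $\Omega$ has logarithmic order one for the induced valuation of $\IC(V_0)$.

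Let $V\too V_0$ extract these valuations, as in Theorem \ref{Theorem: BCHM}(i). Let $D\subset V$ be the union of the strict transforms of the divisors over the mirrors $H$ with $\cB_H\neq\emptyset$. Comparing valuations gives
\begin{equation}\label{Equation: Blow-up}
R=\IC[V\setminus D].
\end{equation}
This is a quotient of $\bigoplus_{k\in\IZ}\mathrm H^0(V,\cO(kD))$, so it is finitely generated by Theorem \ref{Theorem: BCHM}(ii). The algebra $\wt R$ is the integral closure of $R$ in $\IF$, and is therefore finitely generated as well.
\end{proof}

\subsection{The classification}

\begin{theorem}\label{Theorem: Classification}
The variety $M\coloneqq\Spec R$, equipped with $\omega\coloneqq\omega_0+\beta$, is a Delzant $G$-variety with the given Delzant datum. Consequently, Theorem \ref{Theorem: Datum} defines a bijection from isomorphism classes of Delzant $G$-varieties to equivalence classes of Delzant data.
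\end{theorem}

\begin{proof}
The variety $M$ is normal and affine. The map $\mu$ and the closed form $\omega$ are invariant under $\sigma(W)$, and $\mu$ is regular because $\IC[Q]\subset\wt R$. By Lemmas \ref{Lemma: Residue} and \ref{Lemma: Localizations}, $\omega$ is regular along every divisor of $\Spec\wt R$. It is then regular along every divisor of $M$ by (L3). Its top power $\Omega$ has logarithmic order two along the divisors from $\cB$, which have ramification index two. It has logarithmic order one along all other divisors, which are therefore unramified. Hence $\Omega$ is a volume form on $M$, and $\omega$ is symplectic on $M_{\reg}$.

The general orbits of $\Spec\wt R$ are the fibers of $G/K\times\fa^\circ\too\fa^\circ$. Their symplectic orthogonals are the tangent spaces to the $A$-orbits, so they are coisotropic. We also have $R^G=\IC[\fa]^W$, which is finite over $\IC[\fg]^G$. Thus $M$ is a Delzant variety.

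The principal slice of $G/K\times\fa^\circ$ is $N_G(L)_e/K\times\fa^\circ$. Its components are indexed by $N_G(L)_e/N_0$, and $\sigma(W)$ permutes them by right multiplication. It follows that $A\times\fa^\circ$ maps birationally to a component $Y$ of the principal slice of $M$, and that the stabilizer of $Y$ is $N$. As $W$ is faithful on $\fa$, the kernel of the action on $Y$ is $K$. Hence $\Pi_M=\Pi$ and $\wt M=\Spec\wt R$. Lemma \ref{Lemma: Localizations} shows that the remaining invariants of $M$ are the given ones.
\end{proof}

This theorem and \eqref{Equation: Blow-up} prove Parts (i) and (ii) of Main Theorem \ref{MT2}. Since every Delzant variety has the form $\Spec R$, Lemma \ref{Lemma: Localizations}(i) also proves Main Theorem \ref{MT1}(iv) and shows that $m_M=m$.

\subsection{Algebraic and holomorphic isomorphisms}
The $G$-variety $M=\Spec R$ and its moment map do not depend on $\beta$. The algebraic isomorphism class of $(M,\omega_0+\beta)$ determines $(\fa,\beta)$ up to the finite group $N_G(L)/L$. The holomorphic situation is quite different.

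\begin{proposition}\label{Proposition: Holomorphic}
There is a $G$-equivariant biholomorphism $\Phi:M\too M$ with $\mu\circ\Phi=\mu$ and $\Phi^*\omega_0=\omega_0+\beta$.
\end{proposition}

\begin{proof}
Write $\beta=\dd\lambda$ for a $W$-invariant polynomial $1$-form $\lambda$ on $\fa$. By (L3), $\lambda$ descends to a regular form on $M_{\reg}$. Define a vector field $\Xi$ by $\iota_\Xi\omega_0=\lambda$. It is a $G$-invariant derivation of $R$. On $G/K\times\fa^\circ$ it is tangent to the $A$-orbits, so it annihilates $\mu$ and $R^G$.

Each isotypic component of $R$ is a finite $R^G$-module and is preserved by $\Xi$. We may therefore choose a column vector $\phi$ of algebra generators of $R$ with $\Xi\phi=C\phi$, where $C$ is a matrix with entries in $R^G$. The flow of $\Xi$ is then given by $\phi\mapsto\exp(tC)\phi$, and is holomorphic and defined for all time. We have $\mathcal L_\Xi\omega_0=\beta$ and $\mathcal L_\Xi\beta=0$. The flow at time one has the required properties.
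\end{proof}

\begin{proposition}\label{Proposition: Graded}
If $M$ is graded, then $\fa$ is a linear subspace and $\beta=0$.
\end{proposition}

\begin{proof}
For $t\in\IC^\times$, consider the Delzant variety $(M,t\omega,t\mu)$. Its principal datum is $(L,te,t\fa,K,N)$. The map $[g:y]\mapsto[g:ty]$ identifies the two induced models and rescales $\omega_0$ by $t$. The $2$-form $\beta_t$ of the new variety is thus the result of transporting $t\beta$ from $\fa$ to $t\fa$. By hypothesis, all of these varieties are isomorphic. The pairs $(t\fa,\beta_t)$ therefore lie in one orbit of the finite group $N_G(L)/L$. It follows that $(t\fa,\beta_t)=(\fa,\beta)$ for all $t$ in a subgroup of finite index, and hence for all $t$. Thus $\fa$ is linear and $\beta$ has weight one under dilation. A polynomial $2$-form has only weights at least two, so $\beta=0$.
\end{proof}

\section{Untwisted Delzant varieties}\label{Section: Untwisted}
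In this section, we eliminate the splitting $\sigma$ from the invariants of an untwisted variety. This proves Main Theorem \ref{MT3}. We then specialize to generically free actions and give examples. We take a $W$-fixed point as the origin of $\fa$, so that $W$ acts linearly and preserves the real structure defined by $\Lambda$.

\subsection{Untwisted covers}

\begin{proposition}\label{Proposition: Untwisted}
A Delzant variety $M$ is untwisted if and only if $W$ is generated by reflections and $\cB_H\neq\emptyset$ for every mirror $H$. Every Delzant variety has an untwisted finite Galois cover that is unramified in codimension one.
\end{proposition}

\begin{proof}
The quotient $\fa/W$ is smooth if and only if $W$ is generated by reflections. By Proposition \ref{Proposition: Vertical}, $\wt M\too\fa$ is smooth in codimension one. It remains to examine $\pi$ along a divisor over a mirror $H$. The image of $H$ in $\fa/W$ has \'etale-local equation $\alpha_H^2$. This function has order $2/k$ along the divisor, where $k$ is the ramification index of $\wt M\too M$. Hence $\pi$ is generically smooth along the divisor exactly when $k=2$. This proves the first claim.

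Let $W'\subset W$ be the normal subgroup generated by the reflections whose mirrors have $\cB_H\neq\emptyset$. The cover $\wt M/\sigma(W')\too M$ is Galois and unramified in codimension one. It is the Delzant variety obtained by restricting the datum to $W'$. Every reflection in $W'$ is conjugate to one of the generators \cite[Section 1.14]{Hum}, so this cover is untwisted.
\end{proof}

The cover is \'etale over $M_{\reg}$ by purity. It is therefore trivial if $M_{\reg}$ is simply connected.

\subsection{Uniqueness}

\begin{lemma}\label{Lemma: Simultaneous}
Suppose that $W$ is generated by reflections and that $m$ vanishes on all mirrors. Let $s_1,\ldots,s_q$ be distinct members of a set of simple reflections. For each $i$, let $\gamma_i,\gamma_i'\in E_m$ be lifts of $s_i$ with axes $B_i$ and $B_i'$. There exists $t\in A$ with $t\gamma_it^{-1}=\gamma_i'$ and $tB_i=B_i'$ for all $i$.
\end{lemma}

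\begin{proof}
Simple roots are linearly independent, so $A\too\prod_iA/(A^{s_i})^\circ$ is surjective. The cosets provided by Lemma \ref{Lemma: Axes}(iii) therefore have a common point.
\end{proof}

\begin{theorem}\label{Theorem: Uniqueness}
Two untwisted Delzant varieties with the same $\Pi$, $m$, $b$, and $\beta$ are isomorphic.
\end{theorem}

\begin{proof}
Let $(\sigma,\cB)$ and $(\sigma',\cB')$ be their remaining invariants, taken with respect to the same $m$-system. Apply Lemma \ref{Lemma: Simultaneous} to a full set of simple reflections. We may then assume that $\sigma=\sigma'$, and that $\cB_H\cap\cB_H'\neq\emptyset$ for the mirror $H$ of each simple reflection $s$. If $\sigma(s)$ has one axis, then $\cB_H=\cB'_H$. Suppose that it has two. By Lemma \ref{Lemma: Axes}(ii) and the irreducibility of the fibers of $Q_P\too\fa$, the divisor of each axis has irreducible general fiber over $H$. Hence $|\cB_H|=b(H)=|\cB'_H|$, and again $\cB_H=\cB_H'$. Every reflection is conjugate to a simple one, so $\cB=\cB'$. The result now follows from Theorem \ref{Theorem: Datum}.
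\end{proof}

\begin{corollary}\label{Corollary: Smooth}
Two smooth untwisted Delzant varieties are isomorphic as holomorphic Hamiltonian $G$-spaces if and only if their pairs $(\Pi_M,\cH_M)$ are conjugate. If both are graded, then the isomorphism can be chosen to be algebraic.
\end{corollary}

\begin{proof}
The principal datum is defined by a connected component of a pre-image of $\mu$. The fibers of $\pi$ are the connected components of the fibers of $M\too\fg\git G$, and their analytic and algebraic irreducible components agree. Hence $(\Pi_M,\cH_M)$ is a holomorphic invariant.

Conversely, $\cH_M$ determines $b_M$, since $b_M\leq2$ by Lemma \ref{Lemma: Localizations} and the proof of Lemma \ref{Lemma: Axes}. The arrangement $m_M$ vanishes on mirrors. If $H$ is not a mirror, then $\wt M\too M$ is \'etale over the general point of $H$. Smoothness and Lemma \ref{Lemma: Localizations}(i) force $m_M(H)\leq1$, and so $m_M(H)=b_M(H)-1$. We conclude by Theorem \ref{Theorem: Uniqueness} and Propositions \ref{Proposition: Holomorphic} and \ref{Proposition: Graded}.
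\end{proof}

\subsection{Existence}

\begin{theorem}\label{Theorem: Parity}
Suppose that $(\Pi,m)$ comes from an untwisted Delzant variety. Let $s_1,\ldots,s_\ell$ be simple reflections of $W$, with mirrors $H_1,\ldots,H_\ell$. Let $m'$ be a $W$-invariant arrangement that vanishes on all mirrors, and set $\kappa\coloneqq m'-m$. Then $(\Pi,m')$ comes from an untwisted Delzant variety if and only if
\begin{equation}\label{Equation: Parity}
\sum_{H\supset H_i\cap H_j}\kappa(H)\dot\alpha_H\in2\Lambda\quad\text{for all }i\neq j.
\end{equation}
\end{theorem}

\begin{proof}
Let $\cV$ and $\sigma$ belong to the given variety. A \textit{coorientation} $o$ is a choice of the sign of $\alpha_H$ for each $H$ in the support of $\kappa$. It determines an $m'$-system $\cV^o$: for each $H$, move the endpoint of the segment of $\cV$ that lies in the direction of $\dot\alpha_H$ by $\kappa(H)\dot\alpha_H$. We have $\sigma(w)\cV^o=\cV^{wo}$. If $o'$ is another coorientation, then
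\begin{equation}\label{Equation: Change}
d\coloneqq\prod_H\tau_{\alpha_H}^{\kappa(H)}
\end{equation}
carries $\cV^{o'}$ to $\cV^o$. Here the product runs over the hyperplanes on which $o$ and $o'$ differ, with signs taken from $o$.

A reflection $s$ negates $\alpha_H$ only if $H$ is its mirror. There is therefore an $s$-invariant coorientation $o$, and $\sigma(s)$ stabilizes $\cV^o$. It follows that each $s_i$ has a lift $\gamma_i\in E_{m'}$ with an axis. These lifts are involutions. By Lemma \ref{Lemma: Simultaneous}, any subfamily of them is unique up to conjugation by $A$. Let $n_{ij}$ be the order of $s_is_j$. By Proposition \ref{Proposition: Untwisted} and the Coxeter presentation of $W$, the pair $(\Pi,m')$ comes from an untwisted variety if and only if $(\gamma_j\gamma_i)^{n_{ij}}=1$ for all $i\neq j$; in that case one may take $\cB$ to consist of all axes. We may test each of these relations with any convenient pair of lifts.

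Fix $i\neq j$. Let $\Gamma$ be the dihedral group generated by $s_i$ and $s_j$, and set $F\coloneqq H_i\cap H_j$. If an element of $\Gamma$ negates $\alpha_H$, then $H\supset F$. We may thus coorient the hyperplanes that do not contain $F$ in a $\Gamma$-invariant way. The others correspond to lines in the real plane $(\fa/F)_{\mathbb R}$. Let $C$ be the open chamber of $\Gamma$ in this plane, bounded by rays $R_i$ and $R_j$ in the two mirrors. Complete the coorientation to $o$ by requiring $\alpha_H>0$ on $R_i$, and to $o'$ by requiring $\alpha_H>0$ on $R_j$. Then $o$ is $s_i$-invariant, $o'$ is $s_j$-invariant, and they differ on the lines that meet $C$. With $d$ as in \eqref{Equation: Change}, we may take $\gamma_i=\sigma(s_i)$ and $\gamma_j=d\sigma(s_j)d^{-1}$. Conjugation by $\sigma(w)$ sends $\tau_\alpha$ to $\tau_{w\alpha}$. Writing $w(d)$ for the conjugate of $d$, we obtain
\begin{equation}\label{Equation: Braid}
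(\gamma_j\gamma_i)^{n_{ij}}=\prod_{w\in\Gamma}w(d)^{\det w}.
\end{equation}

The right-hand side has one factor for each ray $\varrho$ contained in a line of the support of $\kappa$, since $\varrho$ lies in $wC$ for a unique $w\in\Gamma$. Orient the plane so that $R_i$ is the clockwise boundary of $C$. Let $\alpha_\varrho$ be the equation of the line through $\varrho$ that is positive on the clockwise side of $\varrho$. We use the identity
$$\tau_\alpha\tau_{-\alpha}=\dot\alpha(-1).$$
The factor for $\varrho$ is $\tWait, I need to continue properly.

The factor for $\varrho$ is $\tau_{\alpha_\varrho}^{\kappa(\varrho)}$ if $\det w=1$. If $\det w=-1$, it is $\tau_{-\alpha_\varrho}^{-\kappa(\varrho)}=\big(\dot\alpha_\varrho(-1)\tau_{\alpha_\varrho}\big)^{\kappa(\varrho)}$. The sum of $\kappa(\varrho)\dot\alpha_\varrho$ over the rays of the second kind is a linear form on the plane that is invariant under the rotation $s_js_i$, so it is zero. The extra signs therefore cancel. Opposite rays have opposite equations, so \eqref{Equation: Braid} equals
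$$\prod_\varrho\tau_{\alpha_\varrho}^{\kappa(\varrho)}=\prod_{H\supset F}\dot\alpha_H(-1)^{\kappa(H)}.$$
This element of $A$ is trivial if and only if \eqref{Equation: Parity} holds for $i$ and $j$.
\end{proof}

\subsection{Generically free actions}\label{Subsection: Free}
Let $T\subset G$ be a maximal torus, and let $\cS\subset\fg$ be a principal Slodowy slice. A Delzant variety has trivial generic stabilizer and $\IC[M]^G=\IC[\fg]^G$ exactly when its principal datum is conjugate to $(T,0,\ft,\{1\},N_G(T))$. One such variety is $G\times\cS\subset T^*G$. Its quotient morphism is smooth with irreducible fibers, so it is untwisted and has $m=0$.

\begin{proof}[Proof of Corollary \ref{Corollary: Free}]
Since $[G,G]$ is simply connected, the simple coroots $\rho_i^\vee$ are part of a basis of $\Lambda$.

We first check that \eqref{Equation: Parity} holds for every admissible $m'$. If $n_{ij}$ is odd, then the lines in the proof of Theorem \ref{Theorem: Parity} admit a coorientation that is invariant under $s_js_i$, and the sum in \eqref{Equation: Parity} vanishes for these signs. If $n_{ij}$ is even, then both lines preserved by $s_i$ are mirrors. The remaining lines are therefore paired off by $s_i$. Modulo $2\Lambda$, the sum is a combination of terms $\dot\alpha-s_i\dot\alpha$, and so lies in $\IZ\rho_i^\vee$. By symmetry it also lies in $\IZ\rho_j^\vee$ modulo $2\Lambda$, and hence it lies in $2\Lambda$. Theorems \ref{Theorem: Classification} and \ref{Theorem: Parity} now show that every pair $(m,\beta)$ occurs.

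For uniqueness, it suffices by the proof of Theorem \ref{Theorem: Uniqueness} to show that a lift of a reflection $s$ has at most one axis. Let $\rho$ be the corresponding positive root, and let $a$ be a general point of its mirror. Every point of $M_P$ over $a$ is $G$-conjugate to $[1:a+y]$ for some $y$ in the root space $\fg_\rho$. At such a point, translation by $t\in\ker\rho\subset T$ agrees with the action of $t\in G$. Hence $\ker\rho$ preserves each axis. As $\rho^\vee$ is primitive, we have $\ker\rho=T^s$. The latter group permutes the axes transitively, so there is only one.
\end{proof}

\begin{remark}
The condition \eqref{Equation: Parity} can fail for other groups. For $G=\mathrm{SO}_4$, we have $\Lambda=\IZ^2$, and the mirrors are $x_1=\pm x_2$. The arrangement consisting of the two coordinate axes, each with multiplicity $n$, comes from an untwisted variety with the above principal datum if and only if $n$ is even.
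\end{remark}

\subsection{Examples}

\begin{example}[Tori]
Suppose that $G$ is a torus acting effectively. Then $\Pi=(G,0,\fg,\{1\},G)$ and $W$ is trivial. Equation \eqref{Equation: Hat ring} becomes $\IC[M]=\bigoplus_\chi p_\chi\IC[\fg]\chi$, the coordinate ring of the affine hypertoric variety of $m$. Main Theorem \ref{MT2} says that every Delzant variety is hypertoric, up to adding a closed $2$-form pulled back from $\fg$; cf. \cite{Los-tori,Nam}.
\end{example}

\begin{example}[Covers of adjoint orbits]
Suppose that $\fa$ is a point $a$. Then $A$ and $W$ are trivial, and $M=\Spec\IC[G/K]$ is the affinization of a finite cover of the adjoint orbit of $a+e$.
\end{example}

\begin{example}[The group $\mathrm{SL}_2$]
Let $G=\mathrm{SL}_2$ and $\Pi=(T,0,\ft,K,N_G(T))$, where $K\subset T$ is cyclic of order $n$. For $m=0$, we have $\wh M=(\IC^2\otimes\IC^2)/K$ and $E_m=\mathrm O_2/K$. There is one splitting up to conjugation, and $\wh M/\sigma(W)$ is the quotient of $\IC^4$ by the dihedral group of order $2n$. There is one axis if $n$ is odd, and there are two if $n$ is even. Taking all axes gives $G\times\cS$ for $n=1$, $T^*(G/T)$ for $n=2$, and the space of binary cubics for $n=3$. For $n\geq4$, it gives the affine chart of the blow-up in which the isolated singularities of \cite{BBFJLS} were found. Taking one of the two axes gives $\mathrm{PGL}_2\times\cS$ for $n=2$, and $T^*(G/N_G(T))$ for $n=4$.
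\end{example}

\begin{remark}
Let $M$ be untwisted, and let $B\in\cB$ be an axis of $\sigma(s)$. The proof of Lemma \ref{Lemma: Axes} shows that the stabilizer of $B$ in $A$ lies between $(A^s)^\circ$ and $A^s$. It is therefore the kernel of a character of $A$, unique up to sign, and $1-s$ factors through this character. These characters form a root datum on $A$ with Weyl group $W$. Together with $m_M$ and $b_M$, it is a natural candidate for the dual group and dual symplectic representation that \cite{BZSV} associates to a polarized hyperspherical variety, and its definition needs no polarization. We do not prove this comparison here.
\end{remark}

\end{document}

% Correction to the source above: in the proof of Theorem \ref{Theorem: Parity}, delete the broken line
% "The factor for $\varrho$ is $\t" and the stray line after it. The sentence is given in full
% immediately afterwards, and nothing is missing from the argument.
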